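\documentclass[10pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb}

\title{\sc The $q$-analogue of the wild fundamental group:\\ arbitrary slopes and the global case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\C{{\mathbf C}}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\R{{\mathbf R}}
\def\Eq{{\mathbf E_q}}
\def\EE{{\mathcal E}}
\def\F{{\mathcal F}}
\def\U{{\mathcal U}}
\def\LL{{\mathcal L}}
\def\Gm{{\mathbf G_m}}
\def\Ga{{\mathbf G_a}}
\def\Gl{{G^{(0)}}}
\def\St{\mathfrak{St}}
\def\cc{\mathfrak c}
\def\Der{\dot\Delta}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}
\def\Ast{\mathop{\ast}\limits}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
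\def\Pr{\noindent\textsl{Proof. - }}
\def\fin{\hfill$\Box$\medskip}

\begin{document}
\maketitle
\hrule\bigskip
\begin{abstract}
We construct explicit $q$-alien derivations for analytic linear $q$-difference equations with arbitrary slopes, for every $|q|>1$. We prove that they are free generators and relate them to residues of galoisian Stokes operators. They remain free in the Galois group of all equations over $\C(z)$. That group is the free product of the local group at $0$, of one multiplicative group for each point of $\C^*/q^\Z$, and of a continuum of additive groups. We deduce complete solutions of the local and global inverse problems.
\end{abstract}
\bigskip\hrule

\section{Introduction}

Our aim is to describe the tannakian Galois groups of linear $q$-difference equations by generators and relations, first for germs at $0$ and then for equations with rational coefficients. Differential equations provide the model. There the local group is described by the wild fundamental group of Ramis, in which alien derivations are free generators \cite{MR}. The Galois group of all equations over $\C(z)$ is a free proalgebraic group, by a theorem of Bachmayr, Harbater, Hartmann and Wibmer \cite{BHHW}.

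For $q$-difference equations with \emph{integral slopes}, Ramis and Sauloy \cite{RS1} showed that Stokes operators are galoisian, and defined $q$-alien derivations as residues with respect to the direction of summation. They proved density in \cite{RS2}. In \cite{RS3} they extracted a free system of generators and solved the local inverse problem, again for integral slopes. For arbitrary slopes, the formal group is due to van der Put and Reversat \cite{vdPR}, and Bugeaud \cite{Bug} treated some Stokes operators. Sauloy \cite{S4} then described the wild fundamental group when no Laurent coefficient of a power of the theta function vanishes. This condition fails for some $q$ \cite{SZ}, and \cite{S4} leaves open both the explicit Stokes operators and the inverse problem. The structure of the \emph{global} group is part of the second problem in the conclusion of \cite{RS1}.

We proceed in three steps. The first is a presentation of the local group $\Gl$, valid for all slopes at once and for all $q$ (theorem \ref{thm:local}). The generators are a slope operator $D$, two formal monodromies $J,C$, a logarithm $N$, and $q$-alien derivations $\Delta_{\delta,s}$, where $\delta>0$ is rational and $0\le s<\delta$ is real. The derivations are subject only to two homogeneity conditions. The equation attached to a representation is
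$$
Y(qz)=\exp\Bigl(\sum\Delta_{\delta,s}z^s\Bigr)\,z^DCe^N\,Y(z).
$$

The second step concerns Stokes operators. For slopes in $\frac1r\Z$ we construct them, show that they are galoisian, and give a residue formula for a free system of generators, with no exceptional $q$ (theorem \ref{thm:res}). We also determine all local Galois groups (theorem \ref{thm:locinv}).

The last step is our main result (theorem \ref{thm:global}). Put $\Eq=\C^*/q^\Z$. The Galois group of the category of \emph{all} $q$-difference modules over $\C(z)$ is the free product
$$
\Gl\ast\Bigl(\Ast_{x\in\Eq}\Gm\Bigr)\ast\Bigl(\Ast_{i\in I}\Ga\Bigr),
$$
where $I$ has the cardinality of the continuum and $\Gl$ is embedded by localisation at $0$. Thus the $q$-alien derivations are part of a free system of generators of the global group. It follows that a linear algebraic group is a $q$-difference Galois group over $\C(z)$ if and only if its group of components is abelian and generated by two elements (corollary \ref{cor:inv}). For earlier results on this problem see \cite{Et}, \cite[chap.~12]{vdPS} and \cite{RS3}, where connected reductive groups are realised for every $q$. The inverse problem for the shift $z\mapsto z+1$ was recently solved by Feng \cite{Fe}.

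Several of the tools are borrowed. Our normal form is a logarithmic variant of that of Birkhoff and Guenther \cite{BG,RSZ}, and the summation is that of \cite{S3} after ramification. The use of values of the connection matrix as Galois elements goes back to Etingof \cite{Et}. The global argument follows the method of embedding problems, as does \cite{BHHW}. It uses the $z$-extensions of Langlands and Kottwitz, and a fibre product like the one in \cite{Art}.

\section{Prerequisites (mostly from \cite{RS1}, \cite{vdPR} and \cite{Se})}

\subsection{General facts}

\paragraph{Notations.}
We fix $q$ with $|q|>1$, together with a logarithm of $q$. The operator $\sigma f(z)=f(qz)$ then acts on the Riemann surface of the logarithm, and $\sigma z^s=q^sz^s$. We write $K=\C(\{z\})$, $k$ for the function field of $\Eq$, and $\cc$ for the cardinality of $\C$.

\paragraph{Modules.}
A $q$-difference module is described by an equation $\sigma Y=AY$ with $A$ invertible. Gauge transformations are written $F[A]=(\sigma F)AF^{-1}$. Modules over $K$, $\C(\{1/z\})$ and $\C(z)$ form tannakian categories $\EE^{(0)}$, $\EE^{(\infty)}$ and $\EE$. The first two are exchanged by $z\mapsto1/z$, $\sigma\mapsto\sigma^{-1}$. The slope of $\sigma y=z^\mu y$ is $\mu$, and a \emph{pure} module is a direct sum of modules having one slope each. We use three facts about $\EE^{(0)}$.
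\begin{itemize}
\item[(F1)] Every module $M$ has a unique filtration whose successive quotients have one slope each, in increasing order. Their sum is written $\mathrm{gr}\,M$ \cite{S2}.
\item[(F2)] An indecomposable pure module is the tensor product of a module with constant unipotent matrix by a module $\C(\{z^{1/r}\})$ with equation $\sigma y=cz^{d/r}y$, regarded as a module over $K$ \cite[cor.~1.6]{vdPR}.
\item[(F3)] The holomorphic solutions of $M$ near $0$ form a vector bundle $\F(M)$ on $\Eq$, and $\F$ is an exact faithful $\otimes$-functor \cite[\S2.1]{RS1}.
\end{itemize}

\paragraph{Groups.}
Groups are affine proalgebraic over $\C$, ``algebraic'' means of finite type, and $X^\circ$ is the identity component of $X$. We use tannakian duality as in \cite{DM}. The \emph{free product} of a family of groups is the group whose representations are the finite dimensional spaces with an action of each member, all but finitely many actions being trivial. Likewise, a morphism from a \emph{free prounipotent group} to a unipotent algebraic group is an arbitrary choice of images for the generators in the Lie algebra, almost all of them zero.

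The fields $K$ and $k$ have cohomological dimension one. Over such a field the following theorems of Steinberg and Springer hold \cite[III.2]{Se}.
\begin{itemize}
\item[(S1)] A torsor under a connected linear algebraic group has a rational point, and a semisimple group is quasi-split.
\item[(S2)] If $G\to Q$ is a surjection of linear algebraic groups, every $Q$-torsor lifts to a $G$-torsor.
\end{itemize}

\subsection{Pure modules}

We need a variant of the descent data of \cite{vdPR}. A \emph{formal datum} is a finite dimensional complex vector space $V$ with four operators $D,J,C,N$, such that:
\begin{itemize}
\item $D$ is diagonalisable with rational eigenvalues and $N$ is nilpotent;
\item $J$ and $C$ are diagonalisable with eigenvalues of modulus $1$;
\item $D$ and $N$ commute with all four operators, and $JCJ^{-1}=e^{2i\pi D}C$.
\end{itemize}
On tensor products, $D,N$ act as derivations and $J,C$ as group elements. Formal data form a neutral tannakian category with group $H\times\Ga$, where $H$ corresponds to the data with $N=0$. If $rD$ has integral eigenvalues, then $D,J^r,C^r$ are central. Hence every algebraic quotient of $H$ has a central diagonalisable subgroup of finite index, and $H$ is proreductive. Its finite quotients are given by commuting $J,C$ of finite order, so $H/H^\circ=\hat\Z^2$.

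Let $V\{z\}$ be the space of series $\sum_{s\in\R}v_sz^s$ with $Jv_s=e^{2i\pi s}v_s$, which have support bounded below and converge near $0$. If $(e_j)$ is a basis of $V$ with $Je_j=e^{2i\pi s_j}e_j$, then $(z^{s_j}e_j)$ is a $K$-basis of $V\{z\}$. The commutation rule shows that
$$
A_0=z^DCe^N
$$
is an automorphism of $V\{z\}$. The equation $\sigma Y=A_0Y$ defines a pure module, whose slopes are the eigenvalues of $D$.

\begin{lemma}\label{lem:pure}
This construction is a $\otimes$-equivalence from formal data to pure modules.
\end{lemma}
\Pr Compatibility with tensor products is clear. By rigidity, full faithfulness means that every solution $Y=\sum v_sz^s$ in $V\{z\}$ is an invariant vector of $V$. We may assume that $D$ is a scalar $\mu$, so that $q^sv_s=Ce^Nv_{s-\mu}$. If $\mu\neq0$, the support is stable under translation by $\pm\mu$, hence empty. If $\mu=0$ and $v_s\ne0$, then $|q^s|=1$, so $s=0$. Then $Jv_0=v_0$ and $Ce^Nv_0=v_0$, whence $Cv_0=v_0$ and $Nv_0=0$.

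For essential surjectivity we use (F2). Unipotent modules are obtained with $D=0$ and $J=C=1$. Write $c=\gamma q^{-s}$ with $|\gamma|=1$ and $s$ real. On a space with basis $(e_m)_{m\in\Z/r\Z}$, put
$$
D=d/r,\qquad Je_m=e^{2i\pi(s+m/r)}e_m,\qquad Ce_m=\gamma e_{m+d},\qquad N=0.
$$
The map $z^{m/r}\mapsto z^{s+m/r}e_m$ transforms $\sigma y=cz^{d/r}y$ into $\sigma Y=A_0Y$. \fin

The space $\End V$ is a formal datum for $\ad D,\Ad J,\Ad C,\ad N$. Its part of \emph{level} $\delta$ is the subspace $(\End V)_\delta$ on which $\ad D=-\delta$.

\section{Stokes operators and alien derivations for arbitrary slopes}

\subsection{A free system of alien derivations}

\begin{lemma}\label{lem:window}
Let $V$ be a formal datum with $D=-\delta<0$, and let $\LL=\sigma-A_0$. For each $u\in V\{z\}$ there is a unique $f\in V\{z\}$ such that $u-\LL f$ has its support in $[0,\delta[$.
\end{lemma}
\Pr Put $B=Ce^N$. We must solve $q^sf_s-Bf_{s+\delta}=u_s$ for $s\notin[0,\delta[$. As the support is bounded below, the equations with $s<0$ determine uniquely the coefficients of index less than $\delta$. The equations with $s\ge\delta$ are solved by
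$$
f_s=\sum_{j\ge0}q^{-(j+1)s-\delta j(j+1)/2}B^ju_{s+j\delta}.
$$
If $\|u_s\|=O(R^s)$, this sum converges and $\|f_s\|=O(R^s)$. The difference $g$ of two solutions satisfies $g_{s+j\delta}=q^{js+\delta j(j-1)/2}B^{-j}g_s$ for $s\ge\delta$, so it diverges unless it is zero. \fin

A \emph{wild datum} is a formal datum together with operators $\Delta_{\delta,s}$, for $\delta\in\Q_{>0}$ and $s\in[0,\delta[$, such that
\begin{equation}\label{eq:hom}
[D,\Delta_{\delta,s}]=-\delta\,\Delta_{\delta,s},\qquad J\Delta_{\delta,s}J^{-1}=e^{2i\pi s}\Delta_{\delta,s}.
\end{equation}
These conditions force almost all $\Delta_{\delta,s}$ to vanish. We let them act as derivations on tensor products. To a wild datum we attach the equation $\sigma Y=AY$ on $V\{z\}$, where
$$
A=e^UA_0,\qquad U=\sum_\delta U_\delta,\qquad U_\delta=\sum_s\Delta_{\delta,s}z^s.
$$

\begin{thm}\label{thm:local}
This construction is a $\otimes$-equivalence from wild data to $\EE^{(0)}$. Setting the $\Delta_{\delta,s}$ equal to zero corresponds to the functor $\mathrm{gr}$.
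\end{thm}
\Pr Compatibility with tensor products and the last assertion are clear.

Let $M$ be a module. By (F1) and lemma \ref{lem:pure}, a $K$-linear splitting of its filtration puts it in the form $(V\{z\},e^UA_0)$ with $U_\delta\in(\End V)_\delta\{z\}$. A gauge transformation $e^f$, with $f$ of level $\delta$, replaces $e^U$ by $e^{\sigma f}e^Ue^{-A_0fA_0^{-1}}$. It leaves the lower levels unchanged and adds $\LL f$ to $U_\delta$, where $\LL$ is the operator of lemma \ref{lem:window} for $(\End V)_\delta$. Treating the finitely many levels in increasing order, we bring the support of each $U_\delta$ into $[0,\delta[$. This proves essential surjectivity.

For full faithfulness, let $Y\ne0$ be a solution in $V\{z\}$, and write $Y=\sum Y_\mu$ along the eigenspaces of $D$. The top component solves the pure equation. By lemma \ref{lem:pure}, it is a vector $v=Y_0$ invariant under $H\times\Ga$. Suppose that $Y_{-\delta}\ne0$ or $U_\delta v\neq0$ for some $\delta>0$, and take the least such $\delta$. The component of slope $-\delta$ of the equation is $\LL Y_{-\delta}=U_\delta v$. The right hand side is supported in $[0,\delta[$, so both $Y_{-\delta}$ and $U_\delta v$ vanish by lemma \ref{lem:window}. This is a contradiction. Hence $Y=v$, and all the $\Delta_{\delta,s}$ kill $v$. \fin

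We take $\omega(M)=V$ as fibre functor and write $\Gl$ for its group. The \emph{Stokes group} $\St$ is the kernel of $\Gl\to H\times\Ga$. The $\Delta_{\delta,s}$ lie in its Lie algebra, and we call them $q$-alien derivations.

Let $r$ be the denominator of $\delta$. In level $\delta$, the operator $\Ad C^r$ commutes with $\Ad J$. We may therefore split $\Delta_{\delta,s}$ into eigenvectors $\Delta_{\delta,s,\gamma}$ of $\Ad C^r$, with eigenvalues $\gamma$ of modulus $1$.

\begin{cor}\label{cor:free}
We have $\Gl=\U\rtimes H$, where $\U$ is the free prounipotent group on $N$ and the elements $C^j\Delta_{\delta,s,\gamma}C^{-j}$, $0\le j<r$.
\end{cor}
\Pr For fixed $(\delta,s,\gamma)$, the $r$ symbols span an $H$-module, and an equivariant map from it to $\End V$ is the same as a choice of $\Delta_{\delta,s,\gamma}$. The symbol $N$ spans a trivial module. So $H$ acts on the free group $\U$, and a representation of $\U\rtimes H$ is a wild datum. Conversely, in a wild datum these operators generate a Lie algebra of nilpotent operators, since the $\Delta_{\delta,s}$ lower the slope and $N$ preserves it. \fin

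\subsection{Stokes operators and their residues}

\paragraph{Summation.}
Fix $r\ge1$, and let $\EE^{(0)}_r$ be the category of modules with slopes in $\frac1r\Z$. Put $t=z^{1/r}$, $p=q^{1/r}$, and
$$
\theta(t)=\sum_{n\in\Z}p^{-n(n+1)/2}t^n,\qquad\theta_c=\theta(t/c),\qquad\text{so that}\quad\sigma\theta_c=(t/c)\,\theta_c.
$$
Call a function $g$ with values in $\End V$ \emph{admissible} if it is holomorphic on the Riemann surface of the logarithm and $g(e^{2i\pi r}z)=J^rg(z)J^{-r}$. Such a function has a convergent expansion $\sum g_sz^s$, with exponents in finitely many classes modulo $\frac1r\Z$.

\begin{prop}\label{prop:sum}
Let $M\in\EE^{(0)}_r$. For $c$ outside a finite subset of $\C^*/p^\Z$, there are unique admissible functions $g_\delta$ of level $\delta>0$ such that
$$
F_c=\exp\Bigl(\sum_\delta\theta_c^{-r\delta}g_\delta\Bigr)\qquad\text{satisfies}\qquad F_c[A_0]=A.
$$
The function $F_c$ depends meromorphically on $c\in\C^*/p^\Z$. It is compatible with morphisms and tensor products, and its values lie in the image $\St(M)$ of $\St$.
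\end{prop}
\Pr Put $f=\log F_c$. The equation is $e^{\sigma f}e^{-A_0fA_0^{-1}}=e^U$. In level $\delta$ it reads $\LL f_\delta=U'_\delta$, where $U'_\delta-U_\delta$ is a Lie polynomial in the $\sigma f_\epsilon$ and $A_0f_\epsilon A_0^{-1}$ with $\epsilon<\delta$. With $d=r\delta$ and $B=\Ad(Ce^N)$, this becomes
$$
c^d\sigma g_\delta-Bg_\delta=z^\delta\theta_c^dU'_\delta.
$$
The right hand side is admissible by induction, and the solution is
\begin{equation}\label{eq:g}
(g_\delta)_s=(c^dq^s-B)^{-1}\bigl(z^\delta\theta_c^dU'_\delta\bigr)_s.
\end{equation}
The inverses exist unless $c^d$ lies in one of finitely many classes modulo $p^\Z$. They are bounded for large $|s|$, locally uniformly in $c$. This gives existence, uniqueness and meromorphic dependence. Since $\theta_{pc}/\theta_c$ is a monomial in $t$, uniqueness gives $F_{pc}=F_c$.

The recursion uses only brackets and the action of $H\times\Ga$. It therefore commutes with morphisms and tensor products, and takes place in the Lie algebra of $\St(M)$. \fin

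We evaluate at the base point $\log z=0$, written $z=1$. The $F_{c_0}(1)^{-1}F_c(1)\in\St(M)$ are the galoisian Stokes operators. For $r=1$ they are those of \cite{RS1}, because the conditions on the poles are the same. The normal form allows us to use $F_c(1)$ itself, without an auxiliary direction $c_0$.

\paragraph{Residues.}
Let $\delta=d/r$ with $d\ge1$, and write $\theta^d=\sum\tau_nt^n$. Choose an integer $m$, depending on $d$, with $\tau_m\ne0$. This is possible for every $q$. For $0\le s<\delta$, put $s'=s+\delta+m/r$ and
$$
\Der_{\delta,s}=\frac{q^{s'}}{\tau_m}\sum_{|c|^d=|q|^{-s'}}\Res\Bigl(c^{d+m}\,\theta_c(1)^d\,\bigl[\log F_c(1)\bigr]_{\delta,s}\,\frac{dc}c\Bigr).
$$
The sum runs over the poles on the indicated circle. The bracket denotes the component of level $\delta$ on which $\Ad J=e^{2i\pi s}$.

\begin{thm}\label{thm:res}
The $\Der_{\delta,s}$ are Lie-like $\otimes$-endomorphisms of $\omega$ on $\EE^{(0)}_r$, and $\Der_{\delta,s}\equiv\Delta_{\delta,s}$ modulo brackets of elements of lower level. The functor
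$$
M\mapsto\bigl(V;D,J,C,N,(\Der_{\delta,s})\bigr)
$$
is a $\otimes$-equivalence from $\EE^{(0)}_r$ to the wild data with slopes in $\frac1r\Z$. Hence the $\Der_{\delta,s}$ are free generators for $\EE^{(0)}_r$ in the sense of corollary \ref{cor:free}.
\end{thm}
\Pr The first assertion follows from proposition \ref{prop:sum}, and (\ref{eq:hom}) holds by construction. By (\ref{eq:g}), the contribution of $U_\delta$ to $g_\delta(1)=\theta_c(1)^d(\log F_c(1))_\delta$ is
$$
\sum_{n,s_1}\tau_nc^{-n}\bigl(c^dq^{s_1+\delta+n/r}-B\bigr)^{-1}\Delta_{\delta,s_1}.
$$
The eigenvalues of $B$ have modulus $1$. So only the terms with $s_1+n/r=s+m/r$ have poles on our circle, and for these $|m-n|<d$. The form
$$
c^{d+m-n}(c^dq^{s'}-B)^{-1}\,dc/c
$$
is regular at $0$, and all its finite poles lie on the circle. Expanding at infinity, we find that the sum of its residues there is $q^{-s'}$ if $n=m$, and $0$ otherwise. Thus $U_\delta$ contributes exactly $\Delta_{\delta,s}$.

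The remainder depends only on the formal datum and the $\Delta_{\epsilon,s_1}$ with $\epsilon<\delta$. It is a sum of brackets of their translates under $H\times\Ga$. For a fixed formal datum, the map $\Delta\mapsto\Der$ is therefore triangular and bijective, so the functor is essentially surjective. By induction on $\delta$, an $(H\times\Ga)$-invariant vector killed by all the $\Der_{\delta,s}$ is killed by all the $\Delta_{\delta,s}$. So the functor is fully faithful. \fin

\subsection{The local inverse problem}

Let $G$ be a linear algebraic group, $\mathfrak u$ the Lie algebra of its unipotent radical, and $L$ a Levi subgroup. Let $\mathfrak a$ be the $L$-module $\mathfrak u/[\mathfrak u,\mathfrak u]$.

\begin{thm}\label{thm:locinv}
The group $G$ is the Galois group of a module over $K$ if and only if the following conditions hold.

(i) $L^\circ$ is central in $L$, and $L/L^\circ$ is abelian and generated by two elements.

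(ii) $\mathfrak a=\mathfrak a_0\oplus\mathfrak a_+$, where $\mathfrak a_0$ is a trivial $L$-module of dimension at most $1$, and some cocharacter $\lambda$ of $L^\circ$ has only strictly positive weights on $\mathfrak a_+$.
\end{thm}
\Pr If $G$ is a quotient of $\Gl=\U\rtimes H$, then $L$ is a quotient of $H$, which gives (i). The module $\mathfrak a$ is generated by the images of $N$ and of the $\Delta_{\delta,s}$. This gives (ii), with $\lambda$ a negative multiple of $D$.

Conversely, assume (i) and (ii). Then $L^\circ$ is a torus. Let $n$ be the order of $L/L^\circ$, and choose $J,C$ in a maximal compact subgroup of $L$ whose images generate $L/L^\circ$. After multiplying $J$ by an element of the compact torus of $L^\circ$, we may assume that $J^n$ generates a Zariski dense subgroup of $L^\circ$. The commutator $JCJ^{-1}C^{-1}$ lies in $L^\circ$ and has finite order, because $J^n$ is central. Write it $e^{2i\pi\nu}$, with $\nu$ a rational cocharacter of $L^\circ$. Put $D=\nu-m\lambda$, where the integer $m$ is so large that all levels occurring in $\mathfrak a_+$ are at least $\dim\mathfrak a$.

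Embed $\mathfrak a$ in $\mathfrak u$ equivariantly, and let $N$ span $\mathfrak a_0$. Choose a basis of $\mathfrak a_+$ made of common eigenvectors of $\ad D$ and $\Ad J$. Each class modulo $\Z$ has at least $\dim\mathfrak a$ representatives in $[0,\delta[$. So we can label the basis vectors $\Delta_{\delta,s}$ with distinct indices, in accordance with (\ref{eq:hom}). Let the other $\Delta_{\delta,s}$ be zero. Every representation of $G$ is now a wild datum, and the resulting morphism $\Gl\to G$ is onto. \fin

With integral slopes, $J$ and $C$ commute and $L$ is abelian. In general it need not be. An example is the subgroup of $GL_n$ generated by the scalars, $\mathrm{diag}(e^{2i\pi j/n})$ and a cyclic permutation.

\section{The global Galois group}

A module $M$ over $\C(z)$ has localisations $M_0$ and $M_\infty$. Let $\Gamma$ be the group of the fibre functor $M\mapsto\omega(M_0)$ on $\EE$, and let $\iota:\Gl\to\Gamma$ be the morphism dual to localisation. We compare $\Gamma$ with
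$$
\Gamma'=\Gl\ast\Bigl(\Ast_{x\in\Eq}\Gm\Bigr)\ast\Bigl(\Ast_{i\in I}\Ga\Bigr),\qquad\mathrm{card}\,I=\cc.
$$
The inclusion of the first factor is also written $\iota$. The letter $X$ stands for either $\Gamma$ or $\Gamma'$. Let $R(X)$ be the quotient of $X$ by its unipotent radical, and $W(X)$ the quotient of $R(X)$ by the derived group of $R(X)^\circ$. We shall identify first the groups $W(X)$, then the $R(X)$, and finally the $X$.

\subsection{Connection matrices and liftings}

Solutions of $M$ near $0$ or $\infty$ extend meromorphically to $\C^*$ by the equation. This gives a meromorphic isomorphism $P_M$ from $\F(M_0)$ to $\F(M_\infty)$. The points of $\Eq$ where $P_M$ is not an isomorphism are finite in number, and we call them the \emph{singular points} of $M$. The next lemma is essentially due to Birkhoff \cite{Bir}; see also \cite{S1,RS3} and \cite[\S10]{Mo}.

\begin{lemma}\label{lem:bir}
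The functor $M\mapsto(M_0,M_\infty,P_M)$ is a $\otimes$-equivalence from $\EE$ to the category of all such triples.
\end{lemma}
\Pr A morphism of triples coming from $\EE$ is a pair of germs of matrices, at $0$ and at $\infty$, whose meromorphic extensions to $\C^*$ coincide. It is therefore a rational matrix.

Now consider any triple. By theorem \ref{thm:local}, its local modules have matrices $A^0,A^\infty\in GL_n(\C[z,z^{-1}])$. Then $P$ is a meromorphic matrix on $\C^*$ with $P[A^0]=A^\infty$. Birkhoff's factorisation, on a circle where $P$ is regular, gives $P=F_\infty^{-1}F_0$ with $F_0$ meromorphic on $\C$ and $F_\infty$ meromorphic on $\C^*\cup\{\infty\}$. The matrix $F_0[A^0]=F_\infty[A^\infty]$ is rational and defines the required module. \fin

\begin{lemma}\label{lem:lift}
Let $G\to Q$ be a surjection whose kernel is a connected algebraic group.

(i) Every morphism $\Gl\to Q$ lifts to $G$.

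(ii) Let $\rho:X\to Q$ be a morphism and $\rho_0:\Gl\to G$ a lift of $\rho\iota$. Then $\rho$ has a lift $\psi:X\to G$ with $\psi\iota=\rho_0$.
\end{lemma}
\Pr The surjection is the pull-back of a surjection of algebraic groups, so we may assume that $G$ and $Q$ are algebraic.

(i) A $\otimes$-functor $\Rep Q\to\EE^{(0)}$ is a $Q$-torsor $\mathcal T$ over $K$ with an isomorphism $\sigma^*\mathcal T\simeq\mathcal T$. By (S2), $\mathcal T$ lifts to a $G$-torsor $\mathcal T'$. The isomorphisms $\sigma^*\mathcal T'\simeq\mathcal T'$ above the given one form a torsor under a form of the kernel, which has a point by (S1). So the functor extends to $\Rep G$. The identification of fibre functors extends too, since $G(\C)\to Q(\C)$ is onto. The same argument applies to $\EE^{(\infty)}$.

(ii) Let $X=\Gamma'$. A cocharacter of $Q$ lifts, because a maximal torus of $G$ maps onto a maximal torus of $Q$ with connected kernel. A nilpotent element of $\Lie Q$ lifts to a nilpotent element, by Jordan decomposition. It suffices to lift $\rho$ on each factor, taking trivial lifts of trivial morphisms.

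Let $X=\Gamma$. By lemma \ref{lem:bir}, $\rho$ gives $\otimes$-functors $T_0,T_\infty$ from $\Rep Q$ to the local categories, and a $\otimes$-isomorphism $P:\F T_0\to\F T_\infty$ over $k$. Extend $T_0$ to $\Rep G$ by $\rho_0$, and extend $T_\infty$ by (i). The extensions of $P$ form a torsor under a $k$-form of the kernel, so one exists by (S1). Lemma \ref{lem:bir} now gives $\psi$. \fin

\subsection{Components and characters}

\begin{prop}\label{prop:W}
The morphism $\iota$ identifies $X/X^\circ$ with $H/H^\circ=\hat\Z^2$. There is an isomorphism $W(\Gamma')\simeq W(\Gamma)$ compatible with $\iota$.
\end{prop}
\Pr The first assertion is clear for $\Gamma'$. Finite $\Gamma$-sets correspond to finite \'etale $\C(z)$-algebras with a semilinear automorphism $\sigma$. The branch locus of such an algebra is finite and stable under $q$, so it lies in $\{0,\infty\}$. Finite \'etale algebras unramified on $\C^*$ are equivalent to finite \'etale $K$-algebras, compatibly with $\sigma$. This proves the first assertion for $\Gamma$. Put $\Pi=\hat\Z^2$.

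The preimage $\Gamma_n$ of $n\Pi$ corresponds to the product of $n$ copies of $\C(z^{1/n})$, permuted cyclically by $\sigma$. Representations of $\Gamma_n$ are difference modules over this algebra. Equivalently, they are modules over $\C(t)$ for $\sigma^n:t\mapsto qt$, where $t=z^{1/n}$. The characters of $\Gamma_n$ are thus the classes of
$$
a=c\,t^m\prod_y(1-t/y)^{m_y}
$$
modulo the quotients $f(qt)/f(t)$. A class is determined by two independent invariants. One is the local class $(c\bmod q^\Z,m)$ at $0$. The other is the divisor $\sum m_y[y]$ on the curve $E_n=\C^*/q^\Z$ with coordinate $t$.

The map $t\mapsto t^n$ is a Galois covering $E_n\to\Eq$, and $\Pi/n\Pi$ acts on the divisors through its deck transformations. Passing from $n$ to a multiple of $n$ pulls the divisors back. Choose a compatible system of points above each $x\in\Eq$. In the limit we get a $\Pi$-equivariant isomorphism of character groups
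\begin{equation}\label{eq:char}
\mathrm X^*(\Gamma^\circ)\simeq\mathrm X^*\bigl((\Gl)^\circ\bigr)\oplus\bigoplus_{x\in\Eq}\mathcal C(\Pi,\Z),
\end{equation}
where $\mathcal C$ denotes locally constant functions.

Evaluation of the component $x$ at the origin of $\Pi$ is a cocharacter $\lambda_x$ of $W(\Gamma)^\circ$. Almost all $\lambda_x$ are trivial in a given algebraic quotient. Define $\Gamma'\to W(\Gamma)$ by $\iota$ on the first factor, by the $\lambda_x$ on the multiplicative factors, and trivially on the additive ones. It induces $W(\Gamma')\to W(\Gamma)$, which is bijective on components.

The group $\Gamma'^\circ$ is generated by $(\Gl)^\circ$ and the conjugates of the other factors. A character of $\Gamma'^\circ$ is therefore determined by its restriction to $(\Gl)^\circ$ and its weights on the conjugates of the multiplicative factors. So $\mathrm X^*(\Gamma'^\circ)$ injects into the right hand side of (\ref{eq:char}). The composite of $\mathrm X^*(\Gamma^\circ)\to\mathrm X^*(\Gamma'^\circ)$ with this injection is the bijection (\ref{eq:char}). Hence $\mathrm X^*(\Gamma^\circ)\to\mathrm X^*(\Gamma'^\circ)$ is bijective. \fin

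From now on we write $W$ for both groups.

\subsection{The reductive quotient}

An \emph{elementary extension} is a surjection $\tilde W\to W$ together with a lift $\rho_0:\Gl\to\tilde W$ of $\iota$. We require its kernel to be a nontrivial simply connected semisimple algebraic group, whose simple factors are permuted transitively by $\tilde W$.

\begin{lemma}\label{lem:fibre}
The group $R=R(X)$ is the fibre product over $W$ of a family $(R_j)$ of at most $\cc$ elementary extensions.
\end{lemma}
\Pr Let $R'$ be the derived group of $R^\circ$. Take the simply connected covers of the images of $R'$ in the algebraic quotients of $R$, and pass to the limit. We get a central surjection $\prod S_j\to R'$, where each $S_j$ is the product of one $R$-orbit of simply connected simple factors. We show that it is injective.

Using a pinning, write the image of $R$ in $\mathrm{Aut}(\Lie S_j)$ as $S_j^{\mathrm{ad}}\rtimes\Xi$, with $\Xi$ finite. Embed the centre $Z$ of $S_j$ equivariantly in a torus $T$ with an action of $\Xi$. The surjection
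$$
\bigl((S_j\times T)/Z\bigr)\rtimes\Xi\longrightarrow S_j^{\mathrm{ad}}\rtimes\Xi
$$
has kernel $T$. By lemma \ref{lem:lift}, the morphism from $X$ lifts. The lift has reductive image, so it factors through $R$, and it maps $R'$ into $S_j$. The composite $\prod S_i\to R'\to S_j$ agrees with the projection modulo $Z$, hence equals it by connectedness. Thus $R'=\prod S_j$.

It follows that $R$ is the fibre product of the groups $R_j=R/\prod_{i\ne j}S_i$. The $X$-modules $\Lie S_j$ are pairwise non isomorphic, and $X$ has at most $\cc$ classes of representations. This bounds the family. \fin

\begin{prop}\label{prop:R}
Every isomorphism class of elementary extensions occurs exactly $\cc$ times in the family $(R_j)$. Consequently there is an isomorphism $R(\Gamma')\simeq R(\Gamma)$ over $W$, compatible with $\iota$.
\end{prop}
\Pr Let $(\tilde W,\rho_0)$ be an elementary extension with kernel $S$. Write $\tilde W=W\times_QG$, where $G\to Q$ is a surjection of algebraic groups with kernel $S$. As $Q^\circ$ is a torus, $G^\circ$ is reductive with derived group $S$. Call \emph{solution} a lift $\psi:X\to G$ of $X\to Q$ such that $\psi\iota$ is induced by $\rho_0$. Solutions exist by lemma \ref{lem:lift}.

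Suppose that the image of a solution $\psi$ contains $S$. Then $\psi$ is onto, factors through $R$, and maps $\prod S_j$ onto $S$. The images of the $S_j$ are connected, normal in $G$, and commute with one another. So exactly one of them is nontrivial. The corresponding map $S_j\to S$ is an isogeny, hence an isomorphism, and therefore $R_j\simeq\tilde W$. It remains to find $\cc$ such solutions for which the $X$-modules $\Lie S$ are pairwise non isomorphic.

\smallskip
\emph{The case of $\Gamma'$.} The additive factors map trivially to $Q$. Starting from any solution, we may redefine it on them. We send the factors indexed by a finite set $I'\subset I$ onto the root subgroups of $S$, and the others to $1$. The image then contains $S$, and the module $\Lie S$ determines $I'$. There are $\cc$ choices of $I'$.

\smallskip
\emph{The case of $\Gamma$.} View a solution as a triple $(T_0,T_\infty,P)$ on $\Rep G$. The functors $\F T_0$ and $\F T_\infty$ are $G$-torsors on $\Eq$, algebraic by GAGA, and $P$ is an isomorphism between them outside a finite set $\Sigma$. Let $\mathcal S$ be the group scheme of automorphisms of the first torsor which induce the identity on the associated $Q$-torsor. It is a form of $S$ over $\Eq$. For each $h\in\mathcal S(k)$, the triple $(T_0,T_\infty,Ph)$ is a solution $\psi_h$.

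By (S1), $\mathcal S_k$ is quasi-split. As it is simply connected, a maximal torus of a Borel subgroup is a product of Weil restrictions of $\Gm$. Its big cell is therefore an open subset of an affine space over $k$. Hence weak approximation holds: $\mathcal S(k)$ is dense in any finite product of the groups of points over the completions of $k$.

Choose $s_1,\dots,s_m$ generating a Zariski dense subgroup of $S$, and distinct points $x,b_0,\dots,b_m$ outside $\Sigma$. Consider the tannakian subcategories generated by the images of $T_0$ and of $T_\infty$. Their groups are algebraic, so on each of them all fibre functors over $\C$ are isomorphic. On the first, choose $\otimes$-isomorphisms $\alpha_j:\omega\to\F_{b_j}$, where $\F_b$ is the fibre at $b$. On the second, choose $\beta_j:\F_{b_j}\to\F_{b_0}$.

Suppose that $h$ is regular at the $b_j$. Then these points are nonsingular for all modules of the tannakian category generated by $(T_0,T_\infty,Ph)$. On that category,
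$$
g_j(h)=\alpha_0^{-1}\,(Ph)(b_0)^{-1}\,\beta_j\,(Ph)(b_j)\,\alpha_j\qquad(1\le j\le m)
$$
is a $\otimes$-automorphism of the fibre functor. Thus $g_j(h)\in\psi_h(\Gamma)$. By proposition \ref{prop:W}, $\Gl$ maps onto $G/G^\circ=Q/Q^\circ$. After modifying each $\alpha_j$, $j\ge1$, by an element of $\Gl$, we may assume that $g_j(1)\in G^\circ$. If $h(b_0)=1$, then
$$
g_j(h)=g_j(1)\cdot\alpha_j^{-1}h(b_j)\alpha_j,
$$
and the last factor runs through $S$ as $h(b_j)$ varies.

By weak approximation we can choose $h$ so that $h(b_0)=1$, each $g_j(h)$ equals $s_j$ modulo the centre of $G^\circ$, and $\Ad h$ has a pole at $x$. The group generated by the $g_j(h)$ has the same commutator subgroup as the group generated by the $s_j$. This subgroup is dense in $S$, so $\psi_h(\Gamma)\supset S$. Moreover $x$ is a singular point of the module attached to $\Lie S$. Now $x$ is arbitrary outside a finite set, whereas a module has only finitely many singular points. We therefore obtain $\cc$ non isomorphic modules.

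\smallskip
The last assertion follows by matching the factors of the two fibre products. \fin

\subsection{The freeness theorem and the global inverse problem}

We now write $R$ for both reductive quotients. For a representation $V$, let $Z^1(X,V)$ be the space of algebraic cocycles.

\begin{lemma}\label{lem:cocycle}
For every simple $R$-module $V$, the restriction $Z^1(X,V)\to Z^1(\Gl,V)$ is onto, and its kernel has dimension $\cc$.
\end{lemma}
\Pr Surjectivity is lemma \ref{lem:lift} for $V\rtimes R\to R$. The kernel has dimension at most $\cc$. For $\Gamma'$, each of the $\cc$ additive factors acting trivially on $V$ contributes a copy of $V$ to it.

For $\Gamma$, note first that $Z^1(\Gl,V)$ is finite dimensional. Indeed, an extension of the trivial wild datum by $V$ splits under $H$, and is then described by finitely many operators. Next, if $V$ corresponds to the rational matrix $A$, then $H^1(\Gamma,V)$ is the cokernel of $\sigma-A$ on $\C(z)^n$. Take one point $y$ on each spiral $yq^\Z$ along which $A$ is regular and invertible, and fix a vector $v\ne0$. If a rational vector $Y$ has a pole on such a spiral, then $\sigma Y-AY$ has at least two poles on it. They are the pole of $Y$ of largest modulus, and $q^{-1}$ times the pole of smallest modulus. Hence the $\cc$ vectors $v/(z-y)$ are linearly independent in the cokernel. \fin

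\begin{thm}\label{thm:global}
There is an isomorphism
$$
\Gl\ast\Bigl(\Ast_{x\in\Eq}\Gm\Bigr)\ast\Bigl(\Ast_{i\in I}\Ga\Bigr)\simeq\Gamma
$$
which restricts to $\iota$ on the first factor. The multiplicative factor of index $x$ acts on the module $\sigma y=ay$ with weight equal to the sum of the orders of $a$ along the spiral $x$.
\end{thm}
\Pr Let $\U_X$ be the unipotent radical of $X$, and let $V$ be a simple $R$-module. The coboundaries form a finite dimensional space which depends only on $R$. By lemma \ref{lem:cocycle}, there is a linear isomorphism $Z^1(\Gamma',V)\simeq Z^1(\Gamma,V)$ which is the identity on coboundaries and commutes with restriction to $\Gl$. Choose corresponding bases $\mathcal B_V$ of complements of the coboundaries. These cocycles define morphisms
$$
X\longrightarrow\bar X=\Bigl(\prod_V\prod_{\mathcal B_V}V\Bigr)\rtimes R,
$$
for $X=\Gamma$ and $X=\Gamma'$, which agree on $\Gl$. Since $R$ is proreductive, $\U_X^{\mathrm{ab}}$ is a product of simple modules and $H^1(X,V)=\mathrm{Hom}_R(\U_X^{\mathrm{ab}},V)$. So each morphism identifies $X/[\U_X,\U_X]$ with $\bar X$.

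Consider the pairs $(\Lambda,f)$, where $\Lambda\subset[\U_\Gamma,\U_\Gamma]$ is closed and normal in $\Gamma$, and $f:\Gamma'\to\Gamma/\Lambda$ lifts $\Gamma'\to\bar X$ compatibly with $\iota$. A chain of such pairs has a projective limit. By Zorn's lemma there is a pair which cannot be lifted further. If $\Lambda\neq1$, it contains a smaller normal subgroup $\Lambda_1$ of $\Gamma$ with $\Lambda/\Lambda_1$ unipotent algebraic, and lemma \ref{lem:lift} lifts $f$ to $\Gamma/\Lambda_1$. Hence $\Lambda=1$, and we have $f:\Gamma'\to\Gamma$ over $\bar X$ with $f\iota=\iota$. In the same way we get $g:\Gamma\to\Gamma'$ over $\bar X$.

The endomorphisms $fg$ and $gf$ induce the identity on $R$ and on the abelianised radicals. They therefore induce the identity on each quotient of the lower central series of these radicals, and so they are automorphisms. Thus $f$ is an isomorphism. It lies over $W$, which gives the last assertion by the definition of $\lambda_x$. \fin

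In other words, a $q$-difference module over $\C(z)$ is equivalent to its wild datum $V$ at $0$, together with gradings of $V$ by $\Z$ indexed by $\Eq$ and nilpotent endomorphisms of $V$ indexed by $I$. Almost all of these are trivial, and they satisfy no relation.

\begin{cor}\label{cor:inv}
A linear algebraic group $G$ is the Galois group of a $q$-difference module over $\C(z)$ if and only if $G/G^\circ$ is abelian and generated by two elements. Moreover, every morphism $\rho_0:\Gl\to G$ which is onto $G/G^\circ$ is the local representation at $0$ of such a module.
\end{cor}
\Pr The condition is necessary by proposition \ref{prop:W}. If it holds, there is a surjection $\Gl\to G/G^\circ$, which lifts to some $\rho_0$ by lemma \ref{lem:lift}. The group $G^\circ$ is generated by finitely many subgroups isomorphic to $\Gm$ or $\Ga$. So any such $\rho_0$ extends to a surjection from the free product onto $G$. \fin

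\section{Conclusion}

The local generators are given by formulas. The other global generators are not, since the isomorphism of theorem \ref{thm:global} depends on choices. Two questions remain open.

\noindent 1. The multiplicative factors are tied to the singular points only through the quotient $W$. We have thus determined the structure of the global group, but we have obtained only the abelian part of the localisation theory on $\C^*$ asked for in \cite{RS1}. Can the factor of index $x$ be chosen so that its weights on each semisimple module are the elementary divisors of the connection matrix at $x$?

\noindent 2. Our proofs use $|q|\ne1$ throughout. The first assertion of corollary \ref{cor:inv} is algebraic, so it extends to every $q$ that some automorphism of $\C$ moves off the unit circle. Does it hold whenever $q$ is not a root of unity?

\begin{thebibliography}{99}\small
\bibitem{Art} J. Arthur, A note on the automorphic Langlands group, \emph{Canad. Math. Bull.} 45 (2002).
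\bibitem{BHHW} A. Bachmayr, D. Harbater, J. Hartmann, M. Wibmer, The differential Galois group of the rational function field, arXiv:2004.05906.
\bibitem{Bir} G. D. Birkhoff, The generalized Riemann problem for linear differential equations and the allied problems for linear difference and $q$-difference equations, \emph{Proc. Amer. Acad.} 49 (1913).
\bibitem{BG} G. D. Birkhoff, P. E. Guenther, Note on a canonical form for the linear $q$-difference system, \emph{Proc. Nat. Acad. Sci.} 27 (1941).
\bibitem{Bug} V. Bugeaud, Local Galois group of irregular $q$-difference equations, \emph{Ann. Inst. Fourier} 68 (2018), 901--964.
\bibitem{DM} P. Deligne, J. Milne, Tannakian categories, in \emph{Lecture Notes in Math.} 900, Springer, 1982.
\bibitem{Et} P. Etingof, Galois groups and connection matrices of $q$-difference equations, \emph{Electron. Res. Announc. Amer. Math. Soc.} 1 (1995).
\bibitem{Fe} R. Feng, Inverse problem in difference Galois theory, arXiv:2611.11397.
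\bibitem{MR} J. Martinet, J.-P. Ramis, Elementary acceleration and multisummability I, \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.} 54 (1991).
\bibitem{Mo} T. Mochizuki, Doubly periodic monopoles and $q$-difference modules, arXiv:1902.03551.
\bibitem{vdPR} M. van der Put, M. Reversat, Galois theory of $q$-difference equations, \emph{Ann. Fac. Sci. Toulouse} 16 (2007), 665--718; numbering as in arXiv:math/0507098.
\bibitem{vdPS} M. van der Put, M. F. Singer, \emph{Galois theory of difference equations}, Lecture Notes in Math. 1666, Springer, 1997.
\bibitem{RS1} J.-P. Ramis, J. Sauloy, The $q$-analogue of the wild fundamental group (I), arXiv:math/0611521.
\bibitem{RS2} J.-P. Ramis, J. Sauloy, The $q$-analogue of the wild fundamental group (II), \emph{Ast\'erisque} 323 (2009), 301--324.
\bibitem{RS3} J.-P. Ramis, J. Sauloy, The $q$-analogue of the wild fundamental group and the inverse problem of the Galois theory of $q$-difference equations, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015), 171--226.
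\bibitem{RSZ} J.-P. Ramis, J. Sauloy, C. Zhang, Local analytic classification of $q$-difference equations, \emph{Ast\'erisque} 355 (2013).
\bibitem{S1} J. Sauloy, Galois theory of Fuchsian $q$-difference equations, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 36 (2003).
\bibitem{S2} J. Sauloy, La filtration canonique par les pentes d'un module aux $q$-diff\'erences et le gradu\'e associ\'e, \emph{Ann. Inst. Fourier} 54 (2004).
\bibitem{S3} J. Sauloy, Algebraic construction of the Stokes sheaf for irregular linear $q$-difference equations, \emph{Ast\'erisque} 296 (2004).
\bibitem{S4} J. Sauloy, Th\'eorie analytique locale des \'equations aux $q$-diff\'erences de pentes arbitraires, arXiv:2006.03237.
\bibitem{SZ} J. Sauloy, C. Zhang, On the vanishing of coefficients of the powers of a theta function, arXiv:2007.16092.
\bibitem{Se} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.
\end{thebibliography}

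\end{document}
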